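\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Pm}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title{The stochastic Fisher--KPP front up to the critical noise strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Fisher--KPP equation with branching noise,
\[
\partial_tu=\frac12\partial_x^2u+u(1-u)+\sigma\sqrt u\,\dot W(t,x),\qquad t\ge0,\ x\in\R .
\]
Mueller and Tribe proved in 1994 that there is a critical noise strength $\sigma_c\in(0,\infty)$, below which compactly supported solutions can survive and above which they die out. We show that they die out at $\sigma_c$, and we describe the invasion for every $\sigma<\sigma_c$. Every solution converges in law to a mixture of zero and a unique nontrivial equilibrium. There is exactly one random traveling wave, and it attracts all front-like initial conditions exponentially fast. The edge of the solution has a deterministic speed $V(\sigma)>0$, the same for front-like and compactly supported data, and it obeys a central limit theorem. Finally, $V$ is continuous and $V(\sigma)\to0$ as $\sigma\uparrow\sigma_c$.
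\end{abstract}

\section{Introduction}

The Fisher--KPP equation
\begin{equation}\label{kpp}
\partial_tu=\frac12\partial_x^2u+u(1-u)
\end{equation}
is the basic model of an invasion, and its long time behavior is well understood \cite{KPP,AW,Br}. Every nonzero nonnegative solution tends locally to $1$. If the initial condition vanishes on a right half-line, the invaded region advances with speed $\sqrt2$, and the solution, seen from its front, converges to the traveling wave of minimal speed. Thus there is one state behind the front, one speed and one shape. We ask how much of this picture remains when the noise is not small.

\subsubsection*{The Fisher--KPP equation with noise}

If $u$ is the frequency of a gene, random reproduction adds the Wright--Fisher term $\sigma\sqrt{u(1-u)}\,\dot W$ to \eqref{kpp}, where $\dot W$ is space-time white noise. For small $\sigma$, Mueller and Sowers \cite{MS} constructed a random traveling wave, and Mueller, Mytnik and Quastel \cite{MMQ} proved the Brunet--Derrida correction to its speed. See \cite{BMS,EFHP} for weak noise and other nonlinearities, and \cite{KT} for well-posedness. The speed exists for every $\sigma$ by the work of Conlon and Doering \cite{CD}. Mueller, Mytnik and Ryzhik \cite{MMR} extended this to general nonlinearities, proved that $\sigma^2V(\sigma)$ converges as $\sigma\to\infty$, and raised the question of convergence in shape. In this model the state $1$ is absorbing, and strong noise slows the Fisher--KPP front without ever stopping it.

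If $u$ is a population density, the equation is instead
\begin{equation}\label{main}
\partial_tu=\frac12\partial_x^2u+u(1-u)+\sigma\sqrt u\,\dot W(t,x).
\end{equation}
The noise is the same as before at the leading edge, but now the state behind the front fluctuates as well. Equation \eqref{main} is the scaling limit of the long range contact process \cite{MT95} and the standard field equation of directed percolation \cite{Ja}. Here strong noise does stop the invasion. Let us say that a solution \emph{dies out} if $u_t\equiv0$ for some $t$, and that it \emph{survives} otherwise. Mueller and Tribe \cite{MT94} proved that there is $\sigma_c\in(0,\infty)$ such that nonzero compactly supported solutions survive with positive probability if $\sigma<\sigma_c$, and die out almost surely if $\sigma>\sigma_c$.

For $\sigma<\sigma_c$ the following is known. Tribe \cite{Tr} proved that traveling waves exist. Horridge and Tribe \cite{HT} proved uniqueness of the nontrivial translation invariant equilibrium, and convergence to it for initial conditions that are spread over the whole line. Kliem constructed traveling waves from compactly supported data \cite{K17}. She also constructed waves with a deterministic positive speed, and gave a sufficient condition for an initial condition to have that speed \cite{K19}. To our knowledge, the following questions have remained open: the behavior at $\sigma_c$, the limit of a general solution, the uniqueness and attractivity of the wave, and the fluctuations of the front. We answer them below.

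Let $\C$ be the space of continuous $f\ge0$ such that $e^{-\lambda|x|}f(x)$ is bounded for every $\lambda>0$, with the corresponding weighted supremum norms. We set
\[
R(f)=\sup\{x:f(x)>0\},\qquad m_j(f)=\min\Big(1,\int_j^{j+1}f\Big),\qquad m(f)=\sum_{j\in\mathbb Z}m_j(f).
\]
We call $f$ \emph{front-like} if $R(f)<\infty$ and $m(f)=\infty$. As we will see, the second condition is exactly what rules out extinction. The solution seen from its edge is $\bar u_t(x)=u_t(R(u_t)+x)$. A \emph{traveling wave} is a law $\pi$ on $\{f\in\C:R(f)=0\}$ such that the solution started from $\pi$ survives and $\bar u_t$ has law $\pi$ for all $t$.

\begin{theorem}\label{t1}
(i) At $\sigma=\sigma_c$, every compactly supported solution of \eqref{main} dies out almost surely. Its survival probability tends to zero as $\sigma\uparrow\sigma_c$.

(ii) If $\sigma<\sigma_c$, there is a stationary law $\nu$ with $\nu(\{0\})=0$ such that, for every $u_0\in\C$,
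\[
u_t\Rightarrow q\,\delta_0+(1-q)\,\nu\qquad\text{as }t\to\infty,
\]
where $q$ is the probability that the solution dies out. If $\sigma\ge\sigma_c$, then $u_t\Rightarrow0$.
\end{theorem}

\begin{theorem}\label{t2}
Let $\sigma<\sigma_c$. There is exactly one traveling wave $\pi$, and there are positive constants $V=V(\sigma),D,a,c,C$ such that the following holds for every front-like $u_0$.

(i) The laws of the restrictions to $[-at,0]$ of $\bar u_t$ and of a sample from $\pi$ are within total variation distance $Ce^{-ct}$.

(ii) We have $R(u_t)/t\to V$ almost surely, and $(R(u_t)-Vt)/\sqrt t\Rightarrow N(0,D)$.

If $u_0\ne0$ has compact support then, conditionally on survival, (ii) holds with the same $V$ and $D$, and $\bar u_t$ converges to $\pi$ in total variation on bounded intervals.
\end{theorem}

\begin{theorem}\label{t3}
The speed $V(\sigma)$ is continuous on $(0,\sigma_c)$, and $V(\sigma)\to0$ as $\sigma\uparrow\sigma_c$.
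\end{theorem}

Theorem~\ref{t3} is the counterpart for \eqref{main} of the strong noise limit in \cite{MMR}. It does not follow from Theorem~\ref{t1}: a priori, a front supported by an infinite population could advance even though every finite population dies out. We do not obtain the rate at which $V$ vanishes. Our proofs use the self-duality of \eqref{main}, and we make no claim about other nonlinearities.

The theory of the contact process is our guide. The proof of Theorem~\ref{t1}(i) follows the scheme of Bezuidenhout and Grimmett \cite{BG}. The restart and duality arguments go back to \cite{Du,DS87}. Central limit theorems for the edge of contact processes were proved in \cite{GP,Ku,MSw}. For the nearest neighbor process, the vanishing of the critical edge speed rests on the fact that crossing paths must meet \cite{Du}; see \cite{DS87} for other growth models. For \eqref{main} there is no such path structure, and two populations can pass through each other. The main new device is Lemma~\ref{meet}. We run a solution and its dual alternately, always advancing the one that lags behind, and in this way force them to meet with a probability that does not depend on the scale. A second ingredient is Lemma~\ref{cross}, which shows that the support cannot travel far without depositing a prescribed amount of mass.

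Section~\ref{s:pre} collects the basic properties of solutions. The two parts of Theorem~\ref{t1} are proved in Sections~\ref{s:crit} and~\ref{s:cc}. Theorem~\ref{t2} is proved in Section~\ref{s:wave}, and Theorem~\ref{t3} in Section~\ref{s:speed}.

\section{Basic properties of the solutions}\label{s:pre}

\subsection{Rescaling}

Put $\theta=(2\sigma^2)^{-2/3}$. If $u$ solves \eqref{main}, then $2\theta\,u_{\theta t}(\sqrt\theta\,x)$ solves
\begin{equation}\label{eq}
\partial_tu=\frac12\partial_x^2u+\theta u-\frac12u^2+\sqrt u\,\dot W .
\end{equation}
Speeds are multiplied by $\sqrt\theta$, and $\sigma<\sigma_c$ becomes $\theta>\theta_c$. From now on we work with \eqref{eq}. We write $\Pm_f$ for the law of the solution with $u_0=f$, and $\langle f,g\rangle=\int fg$. The constants $c,C>0$ may change from line to line.

\subsection{Standard facts}

A \emph{domain} is a sequence $(O_k)_{k\ge0}$ of open sets, each a locally finite union of intervals. The solution in this domain solves \eqref{eq} in $O_k$, with zero boundary values, for $k\le t\le k+1$. At time $k$ its part outside $O_k$ is discarded. Solutions with no domain specified are on $\R$, and are called \emph{free}. Restrictions of functions in $\C$ to unions of intervals are allowed as initial conditions. We use the following standard facts; see \cite{MT94,Tr,HT,K19}. They extend from fixed to varying domains by concatenation.

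\medskip\noindent\textbf{(P1) Uniqueness.} The solution exists, is unique in law and is strong Markov. Until its support reaches the boundary of the domain, it has the law of the free solution.

\medskip\noindent\textbf{(P2) Comparison.} Consider finitely many solutions in different domains, started at integer times from given data or from restrictions of one another. They can be constructed with a common filtration $(\F_t)$ so that a smaller initial condition and a smaller domain give a smaller solution. Solutions whose domains are disjoint after time $t$ are conditionally independent given $\F_t$. Increasing events for a solution are positively correlated.

Indeed, replace the coefficients by Lipschitz ones and use a single white noise. The solutions are then ordered \cite{Sh}, and they are increasing functions of the noise, hence positively associated. Both properties pass to weak limits. The independence follows from (P1) applied to the sum.

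\medskip\noindent\textbf{(P3) Superposition.} Let $w$ be the solution started from $f$. Given $w$, let $z$ solve
\begin{equation}\label{z}
\partial_tz=\frac12\partial_x^2z+(\theta-w)z-\frac12z^2+\sqrt z\,\dot W',\qquad z_0=g,
\end{equation}
with an independent noise. Then $w+z$ is a solution started from $f+g$. Given $w$, the process $z$ is stochastically dominated by the solution started from $g$. In particular, the solution started from $\sum f_j$ is dominated by a sum of independent solutions started from the $f_j$.

\medskip\noindent\textbf{(P4) Duality.} Let $H_t(f,g)=\E_f\,e^{-\langle u_t,g\rangle}$. If $g$ has compact support, then $H_t(f,g)=H_t(g,f)$. In a domain the same is true with the order of the sets $O_k$ reversed on one side. Moreover, for $h\ge0$,
\begin{equation}\label{theta}
1-H^{\theta+h}_t(f,g)\le e^{ht}\big(1-H^\theta_t(f,g)\big).
\end{equation}
For \eqref{theta}, take independent solutions $u,\tilde u$ with parameters $\theta+h$ and $\theta$, and let $Z_s=\langle u_s,\tilde u_{t-s}\rangle$. The usual duality computation gives $\frac{d}{ds}\E(1-e^{-Z_s})=h\E Z_se^{-Z_s}$, and $Ze^{-Z}\le1-e^{-Z}$.

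\medskip\noindent\textbf{(P5) Girsanov's theorem} \cite{Da}. In a bounded interval, for bounded data and up to a fixed time, the law of $u$ is equivalent to that of super-Brownian motion killed at the boundary. It is continuous in $\theta$ in total variation.

\medskip\noindent\textbf{(P6) Bounds that are uniform in the initial condition.} If $f$ is supported in $[0,1]$, then for $t\ge1/3$ and $x\ge2$,
\begin{gather*}
\Pm_f(u_t=0)\ge e^{-Cm_0(f)},\\
\Pm_f\big(\operatorname{supp}u_s\not\subset[-x,x]\text{ for some }s\le1\big)\le Cm_0(f)e^{-cx^2}.
\end{gather*}
For arbitrary $f$ and $t\ge1/3$ we have $\E_fu_t(x)\le C$. For fixed $t>0$ the laws of $u_t$, free or in a fixed interval, form a tight family as $f$ varies.

When $\int f\le1$, the two displayed bounds are those for super-Brownian motion with growth rate $\theta$ \cite{DIP}, which dominates $u$. For larger $f$ one also uses that $\E u_t$ is a subsolution of the deterministic equation, by Jensen's inequality. Hence it is at most $C(1+1/t)$, with Gaussian decay away from the support, however large $f$ is.

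\medskip
Combining (P3) and (P6), we obtain for every $f$
\begin{equation}\label{die}
\Pm_f(u_1=0)\ge e^{-Cm(f)}.
\end{equation}
For every $f$ supported in $(-\infty,0]$ and $x\ge0$ we obtain
\begin{equation}\label{range}
\Pm_f\Big(\sup_{s\le1}R(u_s)>x\Big)\le Ce^{-cx^2},\qquad
\Pm_f\Big(\sup_{s\le t}R(u_s)>x\Big)\le e^{C(t+1)-x}.
\end{equation}
The second bound follows by iterating the first.

\subsection{Seeds}

Let $\vp\ge0$ be an even, continuous, compactly supported function with $\vp(0)>0$ and $\int\vp\ge1$, and let $\vp_x=\vp(\cdot-x)$. We say that there is a \emph{seed at $x\in\mathbb Z$} at time $t$ if $u_t\ge\vp_x$. Constants may depend on $\vp$.

\begin{lemma}\label{seed}
Let $O$ be a bounded open interval containing $[0,1]$ and the support of $\vp_x$, and let $T\ge1$. The solution in $O$ satisfies $\Pm_f(u_t\ge\vp_x)\ge c\,m_0(f)$ for all $f$ and all $t\in[1,T]$.
\end{lemma}

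\begin{proof}
First fix a bounded initial condition with positive mass in $O$, and $t>0$. We claim that $u_t>\vp_x$ on the support of $\vp_x$ with positive probability. By (P5) it suffices to consider super-Brownian motion. At time $t$ this is a Poisson sum of continuous clusters, and its mean is positive at every point of $O$. So each point has a neighborhood on which a set of clusters of positive intensity is bounded below by a positive constant. Finitely many such neighborhoods cover the support of $\vp_x$, and with positive probability enough clusters of each kind are present. This proves the claim. The probability is lower semicontinuous in $t$, so it is bounded below on compact subsets of $(0,\infty)$.

By comparison, we may now assume that $f$ is supported in $[0,1]$ and has mass $\mu\le1$. Let $Z=\int_0^1u_{1/3}$. Duality and the claim give $\E(1-e^{-Z})\ge c\mu$, while $\Pm(Z>0)\le C\mu$ by (P6). Hence $\Pm(Z\ge c_1)\ge c_1\mu$ for some $c_1>0$. On $\{Z\ge c_1\}$ we repeat the argument, and find that $\int_0^1u_{2/3}\ge c_1$ with conditional probability at least $c_1^2$. By tightness, with conditional probability at least $c_1^2/2$ the function $u_{2/3}$ also lies in a fixed compact set. It then dominates one of finitely many fixed nonzero continuous functions, and the claim applies.
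\end{proof}

We will often apply the lemma to disjoint translates of $O$ along an arithmetic progression. By (P2), this gives the following. Let $I\subset\mathbb Z$, and let $x_j$ be given integers with $|x_j-j|$ bounded. Then the number of seeds at time $t\in[1,T]$ among the points $x_j$, $j\in I$, dominates a sum of independent Bernoulli variables whose total mean is at least $c\sum_{j\in I}m_j(f)$.

We say that the support has \emph{reached} $x$ by time $t$ if $\sup_{s\le t}R(u_s)\ge x$.

\begin{lemma}\label{cross}
Let $K$ be a large integer and let $f$ be supported in $(-\infty,K^{2/3}]$. Let $\tau$ be the first integer time $k\ge1$ at which there is a seed in $[0,K)$ or the support has reached $K$. Call the crossing bad if the support has reached $K$ by time $\tau$. Then, for every integer $T$,
\[
\Pm_f(\tau\le T,\ \text{the crossing is bad})\le CK^{-1/3}+Ce^{-cK^{4/3}}\,\E_f(\tau\wedge T).
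\]
\end{lemma}

\begin{proof}
Let $b=K^{2/3}$ and $\mu_k=\min(1,\sum_{0\le j<K}m_j(u_k))$. Given $\F_k$, a seed appears in $[0,K)$ at time $k+1$ with probability at least $c\mu_k$. Such a seed forces $\tau\le k+1$. Therefore $\E\sum_{k<\tau}\mu_k\le1/c$.

Call a step $k<\tau\wedge T$ \emph{active} if $R(u_{k+1})>b$. Call it \emph{long} if $R$ exceeds $R(u_k)^++b$ during $[k,k+1]$. By \eqref{range}, a step is long with conditional probability at most $Ce^{-cb^2}$. Split $u_k$ at the origin and use (P3), \eqref{die} and \eqref{range}. This shows that a step is active with conditional probability at most $C\mu_k+Ce^{-cb^2}$. A bad crossing with no long step has at least $K/b-2$ active steps. Markov's inequality finishes the proof.
\end{proof}

\section{The proof of Theorem~\ref{t1}: the critical point}\label{s:crit}

\subsection{A good event and its consequences}

\begin{prop}\label{block}
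Suppose that, for the parameter $\theta$, some compactly supported solution survives with positive probability. Then for every $p<1$ there are $\vp$, with support in $[-L,L]$, and integers $L,S$ with the following property. Let $M=100L$ and $J_\pm=\pm50L+[-5L,5L]$. For every integer $x\in J_-\cup J_+$, the solution in $(-M,M)$ started from $\vp_x$ has, with probability greater than $p$, a seed in $J_-$ and a seed in $J_+$ at time $S$.
\end{prop}

We postpone the proof and explain first how the proposition is used. For $i+k$ even, the \emph{cell} $(i,k)$ is the rectangle $(iM-M,iM+M)\times[kS,(k+1)S]$, and its \emph{windows} are $iM+J_\pm$. The cells form a brick wall, which we take as a domain. Call a cell \emph{wet} if the solution in this domain has a seed in one of its windows at time $kS$. The two windows of $(i,k)$ are also windows of $(i\pm1,k+1)$, and different cells of one level evolve independently. So each wet cell makes both cells $(i\pm1,k+1)$ wet with conditional probability at least $p$, independently of the others. The wet cells therefore dominate an oriented site percolation cluster with parameter $p$.

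We fix $p<1$ so large that the following standard facts hold \cite{Du,DS88}. Let $\zeta$ be the number of levels reached by the cluster of the origin.
\begin{itemize}
\item[(O1)] $\Pm(\zeta=\infty)>0$ and $\Pm(k<\zeta<\infty)\le Ce^{-ck}$.
\item[(O2)] Let $I\subset[-k/2,k/2]$ be an interval of length at least $k/10$. The probability that $\zeta=\infty$, but fewer than $99\%$ of the sites of $I$ at level $k$ belong to the cluster, is at most $Ce^{-ck}$.
\item[(O3)] The cluster of a set $A$ of sites at level $0$ is finite with probability at most $e^{-c|A|}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t1}(i)]
Suppose that survival is possible at $\theta_c$. Proposition~\ref{block} concerns finitely many initial conditions, a bounded interval and a bounded time. By (P5), its conclusion also holds for some $\theta<\theta_c$. By (O1), the solution started from $\vp$ then survives with positive probability, which contradicts the definition of $\theta_c$.

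Letting $g\uparrow\infty$ in \eqref{theta} gives $\Pm^\theta_f(u_t\ne0)\le e^{(\theta-\theta_c)t}\,\Pm^{\theta_c}_f(u_t\ne0)$ for $\theta>\theta_c$. The second assertion follows by letting $\theta\downarrow\theta_c$ and then $t\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{block}}

\begin{lemma}\label{steps}
Under the assumption of Proposition~\ref{block}, for every $\delta\in(0,1/2)$ there are $\vp$, $L$ and an integer $T\ge12$ such that the solution in $(-L,L)$ started from $\vp$ has the following properties.

(a) For each integer $t\in[T/4,T)$, it has a seed at time $t$ with probability at least $1-\delta$.

(b) With probability at least $1-\delta$, it has a seed in $[L/2,L)$ at some integer time in $[1,T]$. The same is true for $(-L,-L/2]$.
\end{lemma}

\begin{proof}
Let $\eta=\delta^3/4$. By L\'evy's zero-one law, the conditional probability of survival given $\F_k$ tends to one on the event of survival. Hence some compactly supported state survives with probability at least $1-\eta$. Choose $\vp$ above this state.

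By the same law and \eqref{die}, we have $m(u_k)\to\infty$ on survival. So, by Lemma~\ref{seed}, there is $t_0$ such that the free solution started from $\vp$ has a seed at time $t$ with probability at least $1-2\eta$, for every integer $t\ge t_0$.

For large even $L$, let $T$ be the first integer $t\ge t_0$ at which the solution in $(-L,L)$ has no seed with probability greater than $\delta$. By (P1) and \eqref{range}, $T\to\infty$ as $L\to\infty$, so (a) holds for large $L$. By \eqref{die}, this solution dies in each unit of time with probability at least $e^{-CL}$. Hence $T\le e^{C'L}$.

Let $A_0$ be the event that there is no seed at time $T$. Let $A_+$ and $A_-$ be the complements of the two events in (b). On $A_0\cap A_+\cap A_-$, either the support has not reached $\pm L$ by time $T$, or it has made a bad crossing of $[L/2,L)$ or of $(-L,-L/2]$. By (P1) and Lemma~\ref{cross},
\[
\Pm(A_0\cap A_+\cap A_-)\le2\eta+CL^{-1/3}+Ce^{C'L-cL^{4/3}}\le\delta^3
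\]
for large $L$. The three events are decreasing, $\Pm(A_0)>\delta$, and $\Pm(A_+)=\Pm(A_-)$ by symmetry. Positive correlations give $\delta\,\Pm(A_\pm)^2\le\delta^3$, which is (b).
\end{proof}

We now steer a seed from $x\in J_-\cup J_+$ to a target $y=\pm50L$ in the time $S=300T$. Whenever we have a seed, we can apply (a) or (b) in the interval of length $2L$ around it, by the Markov property and comparison.

As long as at least $2T$ units of time remain, we use the following rule. If the current seed is farther than $L$ from $y$, we apply (b) in the direction of $y$. Otherwise we apply (a) with duration $\lceil T/2\rceil$. When the remaining time lies in $[T,2T)$, we use it up exactly with three applications of (a).

At most $210$ steps bring the seed within distance $L$ of $y$. After that, the rule keeps it within distance $2L$ of $y$, and each application of (a) is followed by at most two of (b). There are thus at most $2100$ steps. All the intervals used lie in $(-M,M)$, and the last seed is within distance $5L$ of $y$. Each of the two targets is therefore missed with probability at most $2100\delta$. Taking $\delta$ small proves Proposition~\ref{block}. \qed

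\section{The proof of Theorem~\ref{t1}: complete convergence}\label{s:cc}

Until the end of Section~\ref{s:wave} we fix $\theta>\theta_c$, and take $\vp,M,S$ from Proposition~\ref{block}. We set $v=M/(4S)$ and $a=v/32$. In this section, constants may also depend on a number $r$ that bounds the supports of the initial conditions.

\subsection{Linear growth}

Call an interval $[4Mj,4M(j+1))$ \emph{heavy} for $f$ if the integral of $f$ over it is at least $1$. Say that $f$ is \emph{dense} in an interval $I$ if at least two thirds of the intervals of this form inside $I$ are heavy.

\begin{lemma}\label{dense}
Let $f$ be supported in $[-r,r]$, let $t$ be a multiple of $S$, and let $I\subset[-vt,vt]$ be an interval of length at least $vt/2$. Then
\[
\Pm_f(u_t\ne0,\ u_t\text{ is not dense in }I)\le Ce^{-ct}.
\]
\end{lemma}

\begin{proof}
From any state, after time $S$ the solution is either zero or has a seed, with probability at least $c$. This follows from \eqref{die} if $m\le1$, and from Lemma~\ref{seed} if $m>1$. When a seed appears at a multiple of $S$, we place a brick wall so that the seed lies in a window, and follow the associated percolation cluster. If the cluster dies, we start again from the current state of $u$.

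Let $\kappa$ be the first multiple of $S$ at which $u$ is zero or an infinite cluster starts. By (O1), $\kappa$ has an exponential tail, uniformly in $f$. By \eqref{range}, outside an event of probability $Ce^{-c\eps t}$ we have $\kappa\le\eps t$, and the support up to time $\eps t$ lies in $[-r-C\eps t,r+C\eps t]$.

For small fixed $\eps$, (O2) then applies to the cells above $I$ at time $t$. A union bound over the starting time costs only a factor $t$. Every interval of length $4M$ contains a whole cell, and a wet cell carries mass at least $1$. The lemma follows.
\end{proof}

\begin{lemma}\label{overlap}
Let $u$ and $\tilde u$ be independent solutions, with initial conditions supported in $[-r,r]$ and $[x-r,x+r]$. Suppose that $t\ge1$ and $|x|\le vt/4$, and let $s$ be the largest multiple of $S$ with $2s\le t-1$. Then
\[
\E\big[H_{t-2s}(u_s,\tilde u_s);\ u_s\ne0,\ \tilde u_s\ne0\big]\le Ce^{-ct}.
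\]
\end{lemma}

\begin{proof}
Enlarging $r$, we may apply Lemma~\ref{dense} to $\tilde u$ after a translation by a multiple of $4M$. So, up to an error $Ce^{-ct}$, both $u_s$ and $\tilde u_s$ are dense in $[-vs/4,vs/4]$. Then at least $ct$ intervals are heavy for both.

Now apply Lemma~\ref{seed} at the time $t-2s\in[1,2S+1]$, with a seed function that is at least $1$ on an interval of length $4M$. The pairing of $\tilde u_s$ with the solution started from $u_s$ then dominates a sum of independent Bernoulli variables with total mean at least $ct$. Hence $H_{t-2s}(u_s,\tilde u_s)\le e^{-ct}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}(ii)]
Let $q(f)$ be the probability of dying out, and let $g$ have compact support. By duality,
\begin{equation}\label{lower}
H_t(f,g)\ge\Pm_g(u_t=0)\to q(g).
\end{equation}
For $\theta\le\theta_c$ we have $q(g)=1$, and so $u_t\Rightarrow0$.

Let $\theta>\theta_c$, and suppose first that $f$ has compact support. Duality gives $H_t(f,g)=\E H_{t-2s}(u_s,\tilde u_s)$, where $u$ and $\tilde u$ start from $f$ and $g$. By Lemma~\ref{overlap},
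\begin{equation}\label{limit}
H_t(f,g)\to q(f)+(1-q(f))\,q(g).
\end{equation}
If $m(f)<\infty$, then $u_1$ has compact support by (P3), \eqref{die} and \eqref{range}. So \eqref{limit} holds in this case too, by the Markov property.

If $m(f)=\infty$, let $f_n=f\1_{[-n,n]}$. By Lemma~\ref{seed}, the number of cells of a fixed brick wall that are wet at time $1$ tends to infinity in probability as $n\to\infty$. Hence $q(f_n)\to0$ by (O3), and $q(f)=0$. Comparison with $f_n$, together with \eqref{lower}, again gives \eqref{limit}.

By the tightness in (P6), $q(g)$ is the Laplace functional of a law $\nu$ on $\C$, and \eqref{limit} is the asserted convergence. The law $\nu$ is stationary because $\E_g\,q(u_t)=q(g)$. It does not charge $0$ because $\inf_gq(g)=0$.
\end{proof}

\subsection{Coupling in a cone}

The next proposition says that additional initial mass, of any size, is not felt in a cone in which a surviving solution has settled.

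\begin{prop}\label{cone}
Let $(w,z)$ be as in (P3), with $w_0$ supported in $[-r,r]$ and $z_0$ arbitrary. For an integer $j\ge3$, let $B_j$ be the event that at some time $t\in[j-1,j]$ either $z_t$ does not vanish on $[-2aj,2aj]$, or $R(w_t)<2aj$. Then
\[
\Pm(B_j,\ w_{j-1}\ne0)\le Ce^{-cj},
\]
with constants that do not depend on $z_0$.
\end{prop}

\begin{proof}
Let $t=j-2$, let $s$ be as in Lemma~\ref{overlap}, and let $g=\lambda\1_{[i,i+1]}$ with $|i|\le vt/4$. Let $\tilde u$ be an independent solution started from $g$. The Markov property at time $s$ and duality give
\begin{align*}
\E\big[e^{-\langle w_t,g\rangle}&-e^{-\langle w_t+z_t,g\rangle};\,w_s\ne0\big]\\
&=\E\big[H_{t-2s}(w_s,\tilde u_s)-H_{t-2s}(w_s+z_s,\tilde u_s);\,w_s\ne0\big].
\end{align*}
The difference on the right vanishes if $\tilde u_s=0$. So the right side is at most $Ce^{-ct}$, uniformly in $\lambda$, by Lemma~\ref{overlap}. For $\lambda\le1$, the left side is at least
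\[
c\lambda\,\E\big[m_i(z_t);\ w_t\ne0,\ \langle w_t,g\rangle\le1\big],
\]
and $\Pm(\langle w_t,g\rangle>1)\le C\lambda$ by (P6). Choosing $\lambda=e^{-\eps t}$ with small $\eps$, we get
\begin{equation}\label{small}
\E[m_i(z_t);\ w_t\ne0]\le Ce^{-ct},\qquad|i|\le vt/4 .
\end{equation}

Given $\F_t$, the future of $z$ is dominated by a free solution. Split $z_t$ into its parts inside and outside $[-vt/4,vt/4]$. By \eqref{die} and \eqref{small}, on $\{w_t\neq0\}$ the inner part dies by time $j-1$, up to an error $Ce^{-cj}$. Since $v/4=8a$, the outer part does not reach $[-2aj,2aj]$ by time $j$, up to the same error, by \eqref{range}.

It remains to bound $R(w)$ from below. Let $s'$ be the last multiple of $S$ before $j-1$. By Lemma~\ref{dense}, we may assume that $w_{s'}$ is dense in $[vs'/2,vs']$. By Lemma~\ref{seed}, there are then $cj$ disjoint bounded intervals to the right of $2aj$, in each of which the solution lives until time $j$ with probability at least $c$. These events are independent, which proves the bound.
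\end{proof}

We will also use that the support cannot jump:
\begin{equation}\label{barrier}
\begin{gathered}
\text{if $z_s=0$ on $[0,\infty)$ and $z=0$ on $[s,t]\times[-b,b]$, where $b>0$,}\\
\text{then $z=0$ on $[s,t]\times[-b,\infty)$.}
\end{gathered}
\end{equation}
To see this, take a smooth $\chi\ge0$ that vanishes on $(-\infty,-b]$ and equals $e^{-x}$ for $x\ge b$. Until $z$ becomes nonzero in $[-b,b]$, the process $e^{-Ct}\langle z_t,\chi\rangle$ is a nonnegative local supermartingale, and it starts from zero.

\section{The proof of Theorem~\ref{t2}}\label{s:wave}

\subsection{A seed at the edge}

By Lemma~\ref{seed} and \eqref{range}, a front-like solution is almost surely front-like at each later time. For an integer $K$, let $E_k$ be the set of $f$ with $f\ge\vp_k$ and $R(f)\le k+K$.

\begin{lemma}\label{edge}
There are $K$ and $c>0$ such that $\Pm_f(u_1\in\bigcup_kE_k)\ge c$ for all front-like $f$. Moreover, $\Pm_f(u_2\in E_k)>0$ for every such $f$ and every $k$.
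\end{lemma}

\begin{proof}
Apply (P3) with $w_0=f\1_{[k,k+1)}$ and $z_0=f-w_0$, and write $m_j=m_j(f)$. By Lemma~\ref{seed} and (P6),
\[
\Pm(w_1\in E_k)\ge(c-Ce^{-cK^2})\,m_k .
\]
Given $w$, the descendants of the mass to the right of $k+1$ die by time $1$ with probability at least $\exp(-C\sum_{j>k}m_j)$. For large $K$, those of the mass to the left of $k$ stay to the left of $k+K$ with probability at least $1/2$. Hence, for large $K$,
\begin{equation}\label{Ek}
\Pm_f(u_1\in E_k)\ge c\,m_k\exp\Big(-C\sum_{j>k}m_j\Big).
\end{equation}
The indices $k$ with $\sum_{j>k}m_j\le1$ have $\sum m_k\ge1$, and a function belongs to at most $K+1$ of the sets $E_k$. Summing \eqref{Ek} over these indices proves the first assertion. The second follows from \eqref{Ek} applied at time $1$, because $m_k(u_1)>0$ with positive probability.
\end{proof}

\subsection{Coupling two fronts}

Suppose that $u_0,u_0'\in E_0$. Let $w$ be the solution started from $\vp$. Given $w$, let $z$ and $z'$ be independent solutions of \eqref{z} started from $u_0-\vp$ and $u_0'-\vp$. Then $u=w+z$ and $u'=w+z'$ are solutions. We call this construction an \emph{attempt}.

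Fix a large integer $j_0$. The attempt \emph{fails} at the first integer $j\ge j_0$ for which, at some time $t\in[j-1,j]$, either $z_t+z_t'$ does not vanish on $[-aj,\infty)$, or $R(w_t)<aj$. It \emph{succeeds} if it never fails.

\begin{lemma}\label{attempt}
If $j_0$ is large, then, uniformly in $u_0,u_0'\in E_0$, the attempt succeeds with probability at least $c$, and fails at time $j$ with probability at most $Ce^{-cj}$.
\end{lemma}

\begin{proof}
The second bound follows from Proposition~\ref{cone} and \eqref{barrier}.

For the first, choose $r$ so that the event $G$ that $w_1\ge\vp$ and $\operatorname{supp}w_1\subset[-r,r]$ has positive probability. Let $p_0>0$ be the survival probability of $\vp$. We apply Proposition~\ref{cone} to $(w,z)$ and $(w,z')$ from time $1$, conditionally on $\F_1$ and on the event $G$. Choose $j_0$ so that the resulting error probabilities for all $j\ge j_0$ add up to at most $p_0/4$. Next, by \eqref{range}, choose $N$ so that a solution supported in $(-\infty,-N]$ reaches $-aj_0$ by time $j_0$ with probability at most $p_0/8$.

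Suppose that $G$ occurs and that $z_1=z_1'=0$ on $[-N,\infty)$. By \eqref{barrier}, the attempt then succeeds with conditional probability at least $p_0/2$.

Finally, $z_0$ and $z_0'$ are supported in $(-\infty,K]$. By (P3), \eqref{die} and \eqref{range}, given $w$ each of $z_1,z_1'$ vanishes on $[-N,\infty)$ with probability at least some $c_N>0$. So the attempt succeeds with probability at least $\Pm(G)\,c_N^2\,p_0/2$.
\end{proof}

Now take two arbitrary front-like initial conditions. We run the two solutions independently until, at an integer time, they lie in sets $E_k$ and $E_{k'}$. We translate them by $k$ and $k'$ and make an attempt. If it fails, we start again from the current states. Let $\tau$ be the time at which the successful attempt begins, and let $Y,Y'$ be the corresponding values of $k,k'$. Lemmas~\ref{edge} and~\ref{attempt} give
\begin{equation}\label{tail}
\Pm(\tau>t)\le Ce^{-ct},
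\end{equation}
uniformly in the initial conditions. For all $t\ge\tau+j_0$ we have
\begin{equation}\label{agree}
R(u_t)-Y=R(u_t')-Y'\ge a(t-\tau),\qquad\bar u_t=\bar u_t'\ \text{ on }[-2a(t-\tau),0].
\end{equation}

\subsection{The traveling wave and the central limit theorem}

Tribe \cite{Tr} proved that a traveling wave $\pi$ exists for every $\theta>\theta_c$. By \eqref{die}, every traveling wave is concentrated on front-like functions. Let $u'$ start from $\pi$. Then \eqref{tail} and \eqref{agree} prove Theorem~\ref{t2}(i), and hence the uniqueness of $\pi$. By \eqref{agree}, it suffices to prove (ii) for the solution started from $\pi$.

For this solution write $R_t=R(u_t)$, and set
\[
\xi_n=R_{n+1}-R_n,\qquad\xi_n^*=\sup_{0\le s\le1}|R_{n+s}-R_n| .
\]
These sequences are stationary. We claim that $\xi_0^*$ has an exponential tail. Forward displacements are bounded by \eqref{range}. For backward displacements, note that on $\{\tau+j_0\le n\}$ we have $R_s\ge Y\ge R_\tau-K$ for all $s\ge n$. By \eqref{range}, outside an event of probability $Ce^{-cn}$ we also have $R_n\le R_j+Cn$ for all integers $0\le j\le n$. Hence
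\[
\Pm\Big(R_n-\inf_{n\le s\le n+1}R_s>Cn+K\Big)\le Ce^{-cn},
\]
and the claim follows by stationarity.

By \eqref{tail} and \eqref{agree}, the conditional law of $(\xi_k)_{k\ge j+n}$ given $\F_j$ is within total variation distance $Ce^{-cn}$ of its unconditional law. So $(\xi_n)$ is uniformly mixing at an exponential rate. The ergodic theorem and Ibragimov's central limit theorem \cite{Ib} for such sequences give (ii) along integer times, with $V=\E\xi_0$ and some $D\ge0$. The bound on $\xi^*_n$ extends this to all times. By \eqref{agree}, $V\ge a>0$.

It remains to show that $D>0$. By mixing, the series $g(\bar u_0)=\sum_{k\ge0}\E[\xi_k-V\,|\,\bar u_0]$ converges in $L^2$. The process $R_n-Vn+g(\bar u_n)$ is a martingale whose increments are stationary, with variance $D$. If $D=0$, this martingale is constant, and the ergodic theorem gives
\begin{equation}\label{ces}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N(R_n-Vn)=R_0+g(\bar u_0)\qquad\text{almost surely.}
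\end{equation}
So, for $\pi$-almost every initial condition, the limit is not random. Run two independent solutions from such an initial condition until time $2$. By Lemmas~\ref{edge} and~\ref{attempt}, with positive probability they lie in $E_0$ and $E_1$ at that time, and the attempt made from there succeeds. Their limits in \eqref{ces} then differ by $1$, which is a contradiction.

\subsection{Compactly supported initial conditions}

Let $w_0\ne0$ have compact support, and apply (P3) with $z_0=\1_{(-\infty,-N]}$. Then $u=w+z$ is front-like. Proposition~\ref{cone} controls all large times, uniformly in $N$, and \eqref{range} controls a bounded time interval when $N$ is large. Together with \eqref{barrier}, they show the following. On the event that $w$ survives, and outside an event whose probability tends to zero as $N\to\infty$, we have
\[
z_t=0\ \text{ on }[-at,\infty),\qquad R(w_t)\ge at\qquad\text{for all large }t .
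\]
On this event $w$ and $u$ eventually have the same edge and agree near it. This gives the law of large numbers.

The limits in law hold for $u$ conditionally on $\F_s$ for each fixed $s$, by the Markov property. The survival event is approximated in probability by $\{w_s\ne0\}\in\F_s$. So these limits also hold conditionally on survival, which completes the proof of Theorem~\ref{t2}. \qed

\section{The proof of Theorem~\ref{t3}}\label{s:speed}

\subsection{Continuity of the speed}

By (P5), Proposition~\ref{block} holds with the same $\vp,L,S$ for all parameters near a given $\theta>\theta_c$. So the constants in Sections~\ref{s:cc} and~\ref{s:wave} can be chosen locally uniformly in $\theta$.

Fix a bounded front-like $f$. The stationary law of $\xi_0$ is the limit in total variation, locally uniformly in $\theta$, of the law of $R(u_{n+1})-R(u_n)$ under $\Pm_f$. Fix $n$, restrict $f$ to a long interval, and solve the equation in a still longer one. By (P1), (P3) and \eqref{range}, this does not change these two edges, outside an event of small probability. By (P5), the law of their difference is therefore continuous in $\theta$ in total variation. Since the exponential tail of $\xi_0$ is locally uniform, $V=\E\xi_0$ is continuous on $(\theta_c,\infty)$.

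\subsection{The speed at the critical point}

Let $\alpha^\theta(t)$ be the supremum of $\E_fR(u_t)^+$ over all $f$ supported in $(-\infty,0]$. It is finite by \eqref{range}, and subadditive in $t$ by the Markov property. Set
\[
V_*=\lim_{t\to\infty}\frac{\alpha^{\theta_c}(t)}t=\inf_{t\ge1}\frac{\alpha^{\theta_c}(t)}t .
\]
Letting $g\uparrow\infty\cdot\1_{(x,\infty)}$ in \eqref{theta} and integrating over $x>0$, we get for $\theta>\theta_c$
\[
V(\theta)\le\frac{\alpha^\theta(t)}t\le e^{(\theta-\theta_c)t}\,\frac{\alpha^{\theta_c}(t)}t .
\]
Hence $\limsup_{\theta\downarrow\theta_c}V(\theta)\le V_*$, and Theorem~\ref{t3} is a consequence of the following proposition.

\begin{prop}\label{zero}
We have $V_*=0$.
\end{prop}

For the rest of the paper we take $\theta=\theta_c$, suppose that $V_*>0$, and write $V=V_*$. We will show that survival is possible, contrary to Theorem~\ref{t1}(i). A \emph{tube} of half-width $h$ and direction $\pm$, starting at $y$, is the domain
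\[
O_k=(y\pm Vk-h,\ y\pm Vk+h).
\]
We first show that thin tubes can be traversed. We then show that a population traversing one tube sends descendants along many tubes of the opposite direction.

\begin{lemma}\label{tube}
For every $\eps>0$ and all large integers $T$, there is a bounded, compactly supported $f$ for which the solution in the tube $O_k=(Vk-\eps T,Vk+\eps T)$ is nonzero at time $T$ with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $\eps'>0$, and choose $t_1$ with $\alpha(t_1)\le(V+\eps'/2)t_1$. The positive parts of the increments of $R$ over successive time intervals of length $t_1$ have conditional means at most $\alpha(t_1)$. By \eqref{range} they have uniformly bounded exponential moments. So, for all $f$ supported in $(-\infty,0]$,
\begin{equation}\label{ld}
\Pm_f\Big(\sup_{s\le T}\,(R(u_s)-Vs)>\eps'T\Big)\le Ce^{-cT}.
\end{equation}
By monotone approximation, choose a bounded $f$ with compact support in $(-\infty,0]$ such that $\E_fR(u_T)^+\ge VT-1$. By \eqref{ld} and \eqref{range}, $R(u_T)^+/T\to V$ in probability for this choice.

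Let $u^*$ be the solution from which, at each integer time $k$, we delete the mass to the left of $Vk-\eps T/2$. Consider
\[
P_k(g)=\Pm_g\big(R(u_{T-k})>VT-\eps T/4\big).
\]
By (P3) this is subadditive in $g$. By \eqref{ld}, it is at most $Ce^{-cT}$ when $g$ is the mass deleted at time $k$. So each deletion lowers $\E P_k(u_k^*)$ by at most $Ce^{-cT}$, and the evolution between deletions does not change it. It follows that $\Pm(u_T^*\ne0)\to1$.

By \eqref{ld} on the right and \eqref{range} on the left, the support of $u^*$ stays inside the tube until time $T$ with probability tending to one. The lemma follows from (P1) and comparison.
\end{proof}

\subsection{A meeting lemma}

Let $\ell$ be a large integer. Call $f$ \emph{fast} if it has compact support in $(-\infty,0]$ and
\[
\Pm_f\big(R(u_\ell)\ge V\ell/2\big)\ge1/2 .
\]
The essential point in the next lemma is that $p_0$ does not depend on $\ell$.

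\begin{lemma}\label{meet}
There is $p_0>0$ such that, for all large $\ell$ and all fast $f$ and $g$,
\[
\frac1{2\ell}\sum_{d=1}^{2\ell}\big(1-H_{d+1}(f,g)\big)\ge p_0 .
\]
\end{lemma}

\begin{proof}
Fix a seed function $\vp$. Let $K$ be a large integer, to be chosen independently of $\ell$, and let $J=\lfloor V\ell/(2K)\rfloor-1$. Let $u$ start from $f$. For $1\le j\le J$, let $\tau_j$ be the first integer time at which there is a seed in $[jK,(j+1)K)$ or the support has reached $(j+1)K$. Call $j$ \emph{good} if $\tau_j\le\ell$ and the support has not reached $(j+1)K$ by time $\tau_j$. The times $\tau_j$ are nondecreasing in $j$, and $\tau_j<\tau_{j+1}$ whenever $j$ is good.

Let $\rho_j$ be the first integer time by which the support has reached $jK$, so that $\rho_j\le\tau_j\le\rho_{j+1}$. By \eqref{range}, the expected number of $j$ for which $\rho_j\le\ell$ and the support has reached $jK+K^{2/3}$ by time $\rho_j$ is at most $C\ell e^{-cK^{4/3}}$. For the other $j$ we apply Lemma~\ref{cross} from time $\rho_j$. The durations that appear in that lemma add up to at most $\ell$. So the expected number of $j$ with $\tau_j\le\ell$ that are not good is at most
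\[
CJK^{-1/3}+C\ell e^{-cK^{4/3}}\le J/100,
\]
if $K$ is fixed large enough and $\ell$ is large. Since $f$ is fast, $\tau_J\le\ell$ with probability at least $1/2$. Hence at least $3J/4$ indices are good with probability at least $1/3$.

Let $\tilde u$ be an independent solution started from $g$, with the corresponding times $\tilde\tau_j$. With probability at least $1/9$, at least $J/2$ indices are good for both solutions. For these indices the sums $\tau_j+\tilde\tau_j$ are distinct and at most $2\ell$. Let $A_d$ be the event that $\tau_j+\tilde\tau_j=d$ for some $j$ that is good for both. Then
\begin{equation}\label{Ad}
\sum_{d=1}^{2\ell}\Pm(A_d)\ge\frac J{18}.
\end{equation}

We now reveal the two solutions one unit of time after another. We advance $u$ until $\tau_1$, then $\tilde u$ until $\tilde\tau_1$, then $u$ until $\tau_2$, and so on. After $\tilde\tau_J$ we advance only $u$. Let $s_i$ and $\tilde s_i$ be the times they have reached after $i$ moves, so that $s_i+\tilde s_i=i$. The choice of the next move depends only on what has been revealed.

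By the Markov property and the symmetry (P4), advancing either solution by one unit, while lowering the index of $H$ by one, preserves the conditional expectation. Therefore
\[
H_{d+1-i}(u_{s_i},\tilde u_{\tilde s_i}),\qquad0\le i\le d,
\]
is a martingale, and $H_{d+1}(f,g)=\E H_1(u_{s_d},\tilde u_{\tilde s_d})$.

On $A_d$ we have $(s_d,\tilde s_d)=(\tau_j,\tilde\tau_j)$, and both states contain a seed in $[jK,(j+1)K)$. By Lemma~\ref{seed}, this gives $1-H_1(u_{s_d},\tilde u_{\tilde s_d})\ge c_K>0$. Thus $1-H_{d+1}(f,g)\ge c_K\Pm(A_d)$, and \eqref{Ad} finishes the proof.
\end{proof}

We set $h=V\ell/10$ and $T=\Lambda\ell$, where $\Lambda$ is a large integer to be chosen later. A tube of half-width $h$ is called \emph{thin}. Let $p_1=p_0/6\le1/2$. A thin tube is \emph{charged} by a state $f$ if the solution in this tube started from $f$ is nonzero at time $T$ with probability at least $p_1$.

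\begin{lemma}\label{turn}
There is $C_1$, independent of $\Lambda$, such that the following holds for all large $\ell$. Let $f$ be fast and supported in $[-3h,0]$. Let $b$ be the solution started from $f$ in the tube $\mathcal B$ that has half-width $C_1\ell$ and direction $-$ and starts at $0$. Then, for each integer $t\in[3\ell,T]$, with probability at least $p_1$ the state $b_t$ charges a thin tube of direction $-$ contained in $\mathcal B$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{tube} with the time $2T+\ell$ and the half-width $h$. Let $g$ be the state of the resulting solution at time $2T$, translated to the left by $2VT+h$. Then $g$ is supported in $[-3h,0]$. With probability at least $1/2$, its conditional probability of living $\ell$ more units of time in the tube is at least $1/2$. In that case $g$ is fast, because $V(\ell-1)-2h\ge V\ell/2$.

By Lemma~\ref{meet}, there is a deterministic $d\le2\ell$ such that $\E[1-H_{d+1}(f,g)]\ge p_0/2$. By \eqref{range} and (P1), there is $C_0$ such that this remains true, with $p_0/3$ in place of $p_0/2$, for the solution confined to $(-C_0\ell,C_0\ell)$.

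The time reversal of the tube that produced $g$ is a thin tube of direction $-$. Consider the solution that starts from $f$, runs in $(-C_0\ell,C_0\ell)$ until time $d+1$, and then runs in the reversed tube for a time $2T$. By duality in the tube, it is nonzero at the end with probability at least $p_0/3=2p_1$.

For $C_1$ large, the whole domain of this solution lies in $\mathcal B$. Also, $d+1\le t$ and $t+T\le d+1+2T$. So the conditional probability that the solution started from $b_t$ lives for a time $T$ in the reversed tube has mean at least $2p_1$. It is therefore at least $p_1$ with probability at least $p_1$.
\end{proof}

\subsection{A good event and its consequences at the critical point}

Let $\eta>0$, and choose $k_0$ with $(1-p_1)^{k_0}\le\eta$. Call a state \emph{$(x,\pm)$-good} if it charges $k_0$ disjoint thin tubes of direction $\pm$ that start within distance $VT/10$ of $x$. This is an increasing property.

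\begin{lemma}\label{good}
If $\Lambda$ and then $\ell$ are large enough, the following holds. Let $f$ be $(x,\pm)$-good, and let $|x'-x|\le VT/2$. Then, with probability at least $1-2\eta$, the solution in $(x-3VT,x+3VT)$ started from $f$ is $(x',\mp)$-good at time $T$.
\end{lemma}

\begin{proof}
By symmetry, assume that the direction is $+$. All the solutions below are coupled as in (P2), so they lie below the solution in $(x-3VT,x+3VT)$. The solutions in the $k_0$ charged tubes are independent. With probability at least $1-\eta$, one of them is nonzero at time $T$.

Fix one of these tubes. Let $y$ be its starting point and $w$ the solution in it. It suffices to show that, outside an event of probability $\eta/k_0$, the event $w_T\ne0$ implies that the state at time $T$ is $(x',-)$-good.

Choose $k$ so that a binomial variable with parameters $k$ and $p_1$ is less than $k_0$ with probability at most $\eta/k_0$. For an integer $C_2$, set
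\[
t_j=\Big\lfloor\frac12\Big(T+\frac{x'-y}V\Big)\Big\rfloor+jC_2\ell,\qquad y_j=y+Vt_j+h,\qquad1\le j\le k .
\]
Let $\mathcal B_j$ be the tube of half-width $C_1\ell$ and direction $-$ that starts at $y_j$ at time $t_j$. Let $b^j$ be the solution in $\mathcal B_j$ started from $w_{t_j}$.

We fix $C_2$, depending only on $C_1$ and $V$, so large that the tubes $\mathcal B_j$ are pairwise disjoint, and $\mathcal B_j$ is disjoint from the tube of $w$ after time $t_j+C_2\ell$. The first term in $t_j$ lies between $T/5-1$ and $4T/5$. So, for $\Lambda$ large, we have $t_k\le T-3\ell$, and all the tubes $\mathcal B_j$ stay in $(x-3VT,x+3VT)$ until time $T$. At time $T$ they lie within distance $VT/10$ of $x'$.

Call stage $j$ \emph{slow} if $\Pm(w_{t_j+\ell}\ne0\,|\,\F_{t_j})<1/2$. If it is not slow, then $w_{t_j}(y_j+\cdot)$ is fast and supported in $[-3h,0]$. Say that a slow stage \emph{scores} if $w_{t_j+\ell}=0$. Say that any other stage scores if $b^j_T$ charges a thin tube of direction $-$ contained in $\mathcal B_j$. By Lemma~\ref{turn}, in both cases stage $j$ scores with probability at least $p_1$ given $\F_{t_j}$.

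This bound remains true if we also condition on which earlier stages scored. Indeed, that information is determined by $\F_{t_j}$ and by $b^1,\dots,b^{j-1}$. After time $t_j$, the domains of these solutions are disjoint from one another, from the domain of $b^j$, and from the domain of $w$. So (P2) applies, once with $b^j$ and once with $w$.

The number of stages that score therefore dominates a binomial variable with parameters $k$ and $p_1$. If $w_T\ne0$, no slow stage scores. If in addition $k_0$ stages score, the state at time $T$ is $(x',-)$-good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zero}]
Say that a state is good at $x$ if it is $(x,+)$-good or $(x,-)$-good. Let $M=10VT$ and $S=20T$. Suppose that the initial condition is good at $-M/2$ or at $M/2$. We apply Lemma~\ref{good} twenty times for each of the two targets $\pm M/2$. This shows that, with probability at least $1-80\eta$, the solution in $(-M,M)$ is good at both $-M/2$ and $M/2$ at time $S$.

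This is the conclusion of Proposition~\ref{block}, with good states in place of seeds. Take $\eta$ with $1-80\eta>p$. The brick wall construction of Section~\ref{s:crit} and (O1) then show that a solution started from a good state survives with positive probability.

A compactly supported good state exists: take a sum of $k_0$ translates of the function given by Lemma~\ref{tube}. So survival is possible at $\theta_c$, which contradicts Theorem~\ref{t1}(i). Hence $V_*=0$, and the proof of Theorem~\ref{t3} is complete.
\end{proof}

\end{document}
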